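\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\F}{\mathbb{F}}
\newcommand{\IMM}{\mathrm{IMM}}
\newcommand{\rr}{\mathop{\mathrm{relrk}}}

\title{An $n^{\Omega(\sqrt{\log n})}$ Lower Bound for Homogeneous Non-commutative Formulas Computing Iterated Matrix Multiplication}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Nisan (STOC 1991) asked whether non-commutative formulas can efficiently simulate algebraic branching programs, that is, whether they can efficiently multiply $n$ matrices of size $n\times n$. Divide and conquer gives homogeneous formulas of size $n^{O(\log n)}$. Tavenas, Limaye and Srinivasan (STOC 2022) proved that homogeneous formulas need size $n^{\Omega(\log\log n)}$.

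We raise this lower bound to $n^{\Omega(\sqrt{\log n})}$, over every field and with no restriction on depth. For a product of $d$ matrices the bound is $d^{\Omega(\sqrt{\log n})}$. We also show that homogenizing a non-commutative depth-$3$ formula of size $s$ can require size $s^{\Omega(\sqrt{\log s})}$.

The proof uses the lopsided partial derivative method. We show that the exponent $\sqrt{\log n}$ is optimal for this method, by constructing a formula of matching size that passes all of its rank tests.
\end{abstract}

\section{Introduction}
\label{sec:intro}

This paper is about the size of formulas that multiply many matrices. The \emph{iterated matrix multiplication} polynomial is
\[
\IMM_{n,d}=\sum_{i_1,\ldots,i_{d-1}\in[n]} y^{(1)}_{1,i_1}\,y^{(2)}_{i_1,i_2}\cdots y^{(d)}_{i_{d-1},1}.
\]
It is complete for algebraic branching programs (ABPs). Splitting the product in the middle and recursing gives a formula of size $(2n)^{\lceil\log d\rceil}=d^{O(\log n)}$. This formula is \emph{non-commutative}, as it never reorders variables. It is also \emph{homogeneous}: every gate computes a homogeneous polynomial.

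Whether this construction is optimal has been studied in several models.

\begin{itemize}
\item For monotone formulas it is optimal up to the constant in the exponent, by work of Shamir and Snir~\cite{SS}.

\item Nisan~\cite{Nisan} proved exponential lower bounds for non-commutative ABPs and asked whether formulas are weaker than ABPs. Exponential lower bounds are now known even for non-commutative circuits (see Raz~\cite{Raz26} and the references there). All of these concern polynomials with no small ABP, so they do not apply to $\IMM$.

\item Nisan and Wigderson~\cite{NW}, and later Limaye, Srinivasan and Tavenas~\cite{LST21}, proved lower bounds for small-depth formulas computing $\IMM$. The second paper introduced the \emph{lopsided} partial derivative method.

\item Tavenas, Limaye and Srinivasan~\cite{TLS} proved a lower bound of $(\log n)^{\Omega(\log d)}=d^{\Omega(\log\log n)}$ for set-multilinear formulas of any depth. It implies the same bound for homogeneous non-commutative formulas, and to our knowledge it is the best previous bound for $\IMM_{n,n}$ in that model. Kush and Saraf~\cite{KS} obtained an $n^{\Omega(\log n)}$ separation between set-multilinear formulas and ABPs, but their ABPs read the variable sets in many orders, which non-commutative ABPs cannot do.
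\end{itemize}

\paragraph{The question.} These results place the homogeneous non-commutative formula size of $\IMM_{n,n}$ between $n^{\Omega(\log\log n)}$ and $n^{O(\log n)}$. The two exponents are exponentially far apart. Is the true exponent a power of $\log n$?

\paragraph{Motivation.} There are three reasons to ask this, besides Nisan's problem itself.
\begin{itemize}
\item The logarithm of formula size is, up to a constant, the depth needed with fan-in $2$. The question is therefore whether the parallel time of iterated matrix multiplication in this model is $(\log n)^{1+o(1)}$ or a larger power of $\log n$.

\item Fournier, Limaye, Malod, Srinivasan and Tavenas~\cite{FLMST} showed that homogeneous formulas can be brought to depth $O(\log d)$ at polynomial cost, and proposed this as a route to separating formulas from ABPs at low degree. An ABP of size $n$ and polylogarithmic degree has formulas of size $n^{O(\log\log n)}$. Any larger separation must therefore be proved at high degree.

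\item The same paper asks whether homogeneous formulas are weaker than formulas of low syntactic degree, and singles out the elementary symmetric polynomials as a test case. Fournier, Limaye, Srinivasan and Tavenas~\cite{FLST} gave a superpolynomial separation in the non-commutative setting. It is natural to ask how large the cost of homogeneity is there.
\end{itemize}

\paragraph{Results.} Our main theorem answers the question. All the lower bounds hold over every field, with absolute implied constants.

\begin{theorem}[Main Result]
\label{thm:main}
For all $n,d\geq2$, every homogeneous non-commutative formula computing $\IMM_{n,d}$ has size $d^{\Omega(\sqrt{\log n})}$.
\end{theorem}

A circuit of fan-in $2$ and depth $\Delta$ unfolds into a formula of size at most $2^\Delta$, which gives the following.

\begin{corollary}
Every homogeneous non-commutative circuit of fan-in $2$ computing $\IMM_{n,n}$ has depth $\Omega(\log^{3/2}n)$, whatever its size.
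\end{corollary}

The proof also applies to polynomials with very small inhomogeneous formulas. Let
\[
E^d_N=\sum_{1\leq i_1<\cdots<i_d\leq N}y_{i_1}\cdots y_{i_d}
\]
be the non-commutative elementary symmetric polynomial.

\begin{theorem}[Cost of Homogenization]
\label{thm:esym}
For all $d\geq2$ and $N\geq2d$, every homogeneous non-commutative formula computing $E^d_N$ has size $d^{\Omega(\sqrt{\log d})}$.
\end{theorem}

Over a field with more than $2d$ elements, Ben-Or's interpolation (see~\cite{SW}) computes $E^d_{2d}$ by a non-commutative formula of depth $3$, syntactic degree $2d$ and size $s=O(d^2)$. By Theorem~\ref{thm:esym}, homogenizing this formula costs $s^{\Omega(\sqrt{\log s})}$.

Theorem~\ref{thm:main} falls short of the upper bound $d^{O(\log n)}$. Our last result shows that the method cannot close the gap. The lopsided method has one rank test for each integer sequence $w$ and base $m$. The tests it applies to ABPs of width $n$ are those with $m^{|w_z|}\leq n$ for all $z$. The terms below are defined in Section~\ref{sec:rank}.

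\begin{theorem}[Limit of the Method]
\label{thm:tight}
For all $n,d\geq2$ there is a homogeneous non-commutative formula of degree $d$ and size $n^{O(1)}d^{O(\sqrt{\log n})}$ that passes, at width $1$, every test $(w,m)$ with $\max_z m^{|w_z|}\leq n$.
\end{theorem}

\section{Preliminaries}
\label{sec:prelims}

\paragraph{Basic notation.} Polynomials have non-commuting variables and coefficients in an arbitrary field $\F$. Logarithms are to base $2$. We write $[m]=\{1,\ldots,m\}$ and $(a,b]=\{a+1,\ldots,b\}$. The letters of a monomial of degree $d$ occupy \emph{positions} $1,\ldots,d$.

\subsection{Homogeneous formulas}

\paragraph{The model.} A formula is a rooted tree with variables or constants at its leaves. A sum gate takes a linear combination of its children, and a product gate multiplies its children in a specified order. The \emph{size} is the number of leaves.

A homogeneous formula of degree $d\geq1$ can be normalized without increasing its size. We remove subformulas computing zero. At each sum gate we remove the children whose degree differs from that of the gate, since their contributions cancel. We absorb constant factors into coefficients, and split products into binary ones. So we assume that all leaves are variables, that the children of a sum gate have equal degree, and that product gates have fan-in $2$. A formula of size $s$ then has fewer than $s$ product gates.

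\paragraph{Cuts.} Each gate occupies an interval of positions. The root occupies $(0,d]$, and a sum gate passes its interval on to its children. If a product gate $v$ occupies $(a,b]$, its children occupy $(a,z_v]$ and $(z_v,b]$, where $z_v-a$ is the degree of the left child. We call $z_v$ the \emph{cut} of $v$. Let $C(v)$ be the set of cuts of the product gates on the path from the root to $v$, including $v$.

\paragraph{Parse trees.} A \emph{parse tree} is obtained by starting at the root and keeping one child of each sum gate reached and both children of each product gate reached. It computes a scalar multiple of a monomial, and the formula is the sum of its parse trees.

The cuts in a parse tree are $1,\ldots,d-1$, each occurring once. They form a \emph{binary search tree}: the cuts below the left child of $v$ are smaller than $z_v$, and those below its right child are larger. The set $C(v)$ is the search path to the key $z_v$.

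For a product gate $v$, let $T_v$ be the sum of the parse trees that contain $v$. Up to a scalar, $T_v$ is the product, in order of position, of the two children of $v$ and of the off-path children of the product gates above $v$. Thus, if $C(v)=\{c_1<\cdots<c_t\}$, $c_0=0$ and $c_{t+1}=d$, then
\begin{equation}
\label{eq:term}
T_v=g_0g_1\cdots g_t,\qquad\text{with $g_i$ homogeneous of degree $c_{i+1}-c_i$.}
\end{equation}

\subsection{Rank tests}
\label{sec:rank}

We use the relative rank of~\cite{NW,LST21}. A \emph{profile} is a sequence of integers $w=(w_0,\ldots,w_d)$ with $w_0=w_d=0$. A \emph{test} is a pair $(w,m)$, where $w$ is a profile and $m\geq2$ is an integer. It assigns to position $p$ the set of variables
\[
X_p=\{x_{p,\alpha}:\alpha\in[m]^{|w_p-w_{p-1}|}\}.
\]
Position $p$ is \emph{rising} if $w_p>w_{p-1}$ and \emph{falling} if $w_p<w_{p-1}$. Otherwise $X_p$ consists of a single variable, written $x_p$.

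Let $U_{(a,b]}$ be the span of the monomials in $X_{a+1}\cdots X_b$. Arrange the coefficients of $g\in U_{(a,b]}$ in a matrix $M(g)$. Its rows are indexed by the choices of letters at the rising positions, and its columns by the choices at the falling positions. Put
\[
\rr(g)=\frac{\operatorname{rank}M(g)}{\sqrt{\#\text{rows}\cdot\#\text{columns}}}.
\]
This measure is subadditive. For $g\in U_{(a,b]}$ and $h\in U_{(b,c]}$ we have
\begin{equation}
\label{eq:rr}
\rr(gh)=\rr(g)\rr(h),\qquad \rr(g)\leq m^{-|w_b-w_a|/2}.
\end{equation}
The equality holds because $M(gh)=M(g)\otimes M(h)$. The inequality holds because the ratio of rows to columns in $M(g)$ is $m^{w_b-w_a}$.

\paragraph{Substitutions.} A \emph{substitution of width $q$} assigns to every position $p$ and every variable $y$ a $q\times q$ matrix $\pi_p(y)$ of linear forms in $X_p$. A monomial $y_1\cdots y_r$ occupying $(a,a+r]$ is sent to $\pi_{a+1}(y_1)\cdots\pi_{a+r}(y_r)$. By linearity, a homogeneous polynomial $g$ occupying $(a,b]$ is sent to a matrix $\pi(g)$ with entries in $U_{(a,b]}$. For polynomials occupying adjacent intervals, $\pi(gh)=\pi(g)\pi(h)$.

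A homogeneous polynomial $f$ of degree $d$ \emph{passes} the test $(w,m)$ \emph{at width $q$} if, for some substitution $\pi$ of width $q$, some entry of $\pi(f)$ has relative rank $1$.

\paragraph{Stack polynomials.} The following is a version of the word polynomials of~\cite{LST21}. Let $w$ be a non-negative profile. Consider the sequences of strings $u_z\in[m]^{w_z}$, $0\leq z\leq d$, in which, for each $p$, one of $u_{p-1},u_p$ is obtained from the other by appending a possibly empty string $\alpha_p$. Define
\[
P_w=\sum_{(u_0,\ldots,u_d)}x_{1,\alpha_1}\cdots x_{d,\alpha_d}.
\]
Here $u_z$ is the content of a stack that is pushed at rising positions and popped at falling ones. The pushed strings are arbitrary and determine the popped strings. Reading backwards gives the converse. So $M(P_w)$ is a permutation matrix and $\rr(P_w)=1$.

\section{Main result}
\label{sec:main}

\paragraph{Proof Overview.} By~\eqref{eq:term} and~\eqref{eq:rr}, a term $T_v$ has small relative rank when $w$ changes value many times along $C(v)$. In the tradition of Raz's random partitions~\cite{Raz09}, the proof of~\cite{TLS} writes the formula as a sum of such terms and then draws a random profile. A profile for width $n$ takes only $O(\log n)$ values, so two cuts agree with probability about $1/\log n$. This is why that proof gains only a power of $\log n$ per cut.

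We use just three values, which we call colours, and we choose the decomposition into terms \emph{after} the profile. Divide the line into about $2^\tau$ cells. In each cell, hide a window at a random place, occupying a $2^{-\tau}$ fraction of the cell. Give everything outside the windows one colour, and repeat inside each window with the next colour.

Every parse tree has to separate the windows from one another. On the way to a typical window it therefore makes cuts in at least $\tau$ different cells. To avoid the surrounding colour, all these cuts must fall inside hidden windows. For a fixed path of the formula this has probability at most $2^{-\tau^2}$. So, each time the scale drops by a factor $2^{O(\tau)}$, the formula either tries $2^{\Omega(\tau^2)}$ sets of cuts or changes colour, which costs a factor $n^{\Omega(1)}$ in rank. We take $\tau\approx\sqrt{\log n}$ and obtain $\Omega(\log d/\tau)$ such factors.

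\subsection{Proof of Theorem~\ref{thm:main}}

Two elementary lemmas come first. The first turns a statement about individual parse trees into a decomposition of the formula. The idea of following a different path in each tree also underlies the tree bias of~\cite{LST22}.

\begin{lemma}
\label{lem:select}
Let $F$ be a homogeneous formula computing $f$. Let $\mathcal G$ be a set of product gates that meets every parse tree of $F$. Then $f=\sum_{v\in\mathcal G'}T_v$ for some $\mathcal G'\subseteq\mathcal G$.
\end{lemma}

\begin{proof}
Call a gate $u$ \emph{covered} if $\mathcal G$ meets every parse tree of the subformula $F_u$ rooted at $u$. For each covered $u$ we construct, by induction, a set $\mathcal G_u\subseteq\mathcal G$ of gates of $F_u$ that meets every parse tree of $F_u$ exactly once.

No leaf is covered. If $u\in\mathcal G$, take $\mathcal G_u=\{u\}$. If $u$ is a sum gate, all its children are covered, and we take the union of their sets. If $u$ is a product gate outside $\mathcal G$, one of its children is covered, since two parse trees avoiding $\mathcal G$ would combine into one for $F_u$. We take the set of that child. The set constructed at the root is the required $\mathcal G'$.
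\end{proof}

The second lemma says that few intervals can be reached quickly in a search tree.

\begin{lemma}
\label{lem:bst}
In a binary search tree, let $J$ be an interval of keys, partitioned into intervals $J_1<\cdots<J_B$ called cells. For each integer $\tau\geq0$, at most $2^\tau-1$ cells contain a key whose search path meets at most $\tau$ cells.
\end{lemma}

\begin{proof}
We use induction on $\tau$. The case $\tau=0$ holds because the path to a key meets that key's cell. Let $\tau\geq1$ and $J\neq\emptyset$, and let $z\in J_i$ be a key of $J$ closest to the root. The lowest common ancestor of two keys lies between them, so $z$ is on the search path to every key of $J$.

Hence a path to a key in $J_1\cup\cdots\cup J_{i-1}$ that meets at most $\tau$ cells meets at most $\tau-1$ of $J_1,\ldots,J_{i-1}$. By induction, at most $2^{\tau-1}-1$ of these cells contain such a key. The same holds to the right of $J_i$. Counting $J_i$ itself, the total is at most $2^\tau-1$.
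\end{proof}

An \emph{$L$-colouring} is a profile with values in $\{0,1,2\}$ that vanishes outside $[L]$. We prove the following more general form of Theorem~\ref{thm:main}.

\begin{theorem}[Refinement of Theorem~\ref{thm:main}]
\label{thm:refined}
Let $\tau\geq5$, $k\geq1$, $q\geq1$ and $m\geq q^4\,2^{\tau^2/2}$ be integers, and put $L=2^{(6\tau+12)k}$. Let $f$ be a homogeneous polynomial of degree $d>L$ that passes $(w,m)$ at width $q$ for every $L$-colouring $w$. Then every homogeneous formula for $f$ has size greater than $2^{\tau^2k/8}$.
\end{theorem}

An \emph{alternation} of a set $C$ of cuts is a pair $c<c'$ of consecutive elements of $C$ with $w_c\neq w_{c'}$. The main step is the next lemma, which we prove after deriving the theorem from it.

\begin{lemma}
\label{lem:colour}
Let $\tau,k,L,d$ be as in Theorem~\ref{thm:refined}. Let $F$ be a homogeneous formula of degree $d$ and size $s\leq2^{\tau^2k/8}$. There is an $L$-colouring $w$ such that every parse tree of $F$ contains a product gate $v$ for which $C(v)$ has at least $k/2$ alternations.
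\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:refined}]
Suppose $f$ has a homogeneous formula of size $s\leq2^{\tau^2k/8}$, and take $w$ from Lemma~\ref{lem:colour}. By Lemma~\ref{lem:select}, $f$ is a sum of fewer than $s$ terms $T_v$, where each $C(v)$ has at least $r=\lceil k/2\rceil$ alternations.

In the factorization~\eqref{eq:term} of such a term, choose $r$ factors whose two endpoints have different colours. Multiply together each run of the remaining factors. This leaves at most $2r+1$ factors. For any substitution $\pi$ of width $q$, an entry of $\pi(T_v)$ is then a sum of at most $q^{2r}$ products. By~\eqref{eq:rr}, each of them has relative rank at most $m^{-r/2}$. So every entry of $\pi(f)$ has relative rank less than
\[
s\,\bigl(q^2/\sqrt m\bigr)^r\leq s\,2^{-\tau^2r/4}\leq s\,2^{-\tau^2k/8}\leq1.
\]
This contradicts the assumption that $f$ passes $(w,m)$.
\end{proof}

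\begin{proof}[Proof of Lemma~\ref{lem:colour}]
Put $K=3k$, $B=2^{\tau+4}$ and $H=2^\tau$, so that $L=(BH)^K$. Identify the keys in $[L]$ with the strings
\[
z=(b_1,h_1,b_2,h_2,\ldots,b_K,h_K)\in([B]\times[H])^K
\]
in lexicographic order. We write $b_i(z)$ and $h_i(z)$ for the coordinates of $z$.

For $0\leq j\leq K$, let $W_j(z)$ be the set of keys that agree with $z$ in the first $j$ pairs. These are nested intervals, with $W_0(z)=[L]$ and $W_K(z)=\{z\}$. For $j<K$, the coordinate $b_{j+1}$ partitions $W_j(z)$ into $B$ intervals, which we call its \emph{cells}.

\medskip\noindent\emph{The colouring.} For every string $\beta\in[B]^j$ with $1\leq j\leq K$, choose $\eta(\beta)\in[H]$ uniformly and independently. The \emph{level} of $z\in[L]$ is the largest $j\in\{0,\ldots,K\}$ such that
\[
h_i(z)=\eta\bigl(b_1(z),\ldots,b_i(z)\bigr)\qquad\text{for all }1\leq i\leq j.
\]
Let $w_z$ be the level of $z$ modulo $3$, and let $w_z=0$ outside $[L]$. Keys of level $K$ are \emph{marked}. There is exactly one marked key for each $(b_1,\ldots,b_K)\in[B]^K$.

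Let $v$ be a product gate with $z_v\in[L]$, and let $0\leq j<K$. We say that $j$ is
\begin{itemize}
\item \emph{rich} for $v$ if $C(v)$ meets more than $\tau$ cells of $W_j(z_v)$;
\item \emph{exposed} for $v$ if some $c\in C(v)\cap W_j(z_v)$ satisfies $h_{j+1}(c)\neq\eta(b_1(c),\ldots,b_{j+1}(c))$.
\end{itemize}
Richness does not depend on $\eta$.

\medskip\noindent\emph{Step 1: for every gate, most rich indices are exposed.} Fix $v$ and a rich index $j$. Choose $\tau$ elements of $C(v)$ in distinct cells of $W_j(z_v)$. They have distinct strings $(b_1,\ldots,b_{j+1})$. If $j$ is not exposed, then $\eta$ takes a prescribed value on each of these $\tau$ strings. This has probability $H^{-\tau}=2^{-\tau^2}$.

Different indices $j$ involve strings of different lengths, so these events are independent. The probability that at least $k/4$ indices are rich but not exposed for $v$ is therefore at most $2^{3k}\,2^{-\tau^2k/4}$. There are fewer than $2^{\tau^2k/8}$ product gates, and $2^{3k-\tau^2k/8}<1$ because $\tau\geq5$. By the union bound we can fix $\eta$ so that
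\begin{equation}
\label{eq:exposed}
\text{for every $v$ with $z_v\in[L]$, fewer than $k/4$ indices are rich but not exposed.}
\end{equation}

\noindent\emph{Step 2: every parse tree has a marked gate with mostly rich indices.} Fix a parse tree. Choose a marked key $x$ uniformly at random, and let $v$ be the gate of this parse tree with cut $x$. It exists because $L<d$.

Fix $j<K$ and condition on $b_1(x),\ldots,b_j(x)$. This determines $W_j(x)$, and $x$ lies in a uniformly random one of its $B$ cells. Since $C(v)$ is the search path to $x$, Lemma~\ref{lem:bst} shows that $j$ fails to be rich with probability at most $2^\tau/B=1/16$. The expected number of indices that are not rich is thus at most $3k/16$.

Fix a marked $x$ for which this number is less than $k/4$. By~\eqref{eq:exposed}, fewer than $k/2$ indices are not exposed for the corresponding gate $v$. Hence more than $k/2$ of the triples
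\[
\{3i,\,3i+1,\,3i+2\},\qquad 0\leq i<k,
\]
consist entirely of exposed indices.

\medskip\noindent\emph{Step 3: each such triple gives an alternation.} As $x$ is marked, all keys of $W_j(x)$ have level at least $j$. A cut witnessing that $j$ is exposed therefore has level exactly $j$, and it lies in $W_j(x)\setminus W_{j+1}(x)$.

A fully exposed triple thus gives three elements of $C(v)$, with three different colours, in
\[
W_{3i}(x)\setminus W_{3i+3}(x).
\]
This set is the union of an interval to the left of $x$ and an interval to the right of $x$. One of the two contains at least two of the three elements. That interval then contains two consecutive elements of $C(v)$ with different colours. The displayed sets are disjoint for different $i$, so $C(v)$ has more than $k/2$ alternations.
\end{proof}

It remains to check that $\IMM$ passes the tests.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
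Every formula for $\IMM_{n,d}$ has size at least $\max\{n,d\}$, because the polynomial has degree $d$ and depends on at least $n$ variables. We may therefore assume $n\geq2^{26}$. Put $m=\lfloor\sqrt n\rfloor$ and $\tau=\lfloor\sqrt{2\log m}\rfloor$. Then $\tau\geq5$ and $m\geq2^{\tau^2/2}$.

Let $k\geq0$ be the largest integer with $L=2^{(6\tau+12)k}<d$. If $k=0$, then $\log d=O(\sqrt{\log n})$ and the bound $n$ suffices. Otherwise $k\geq\log d/(12\tau+24)$.

Let $w$ be an $L$-colouring. As $m^2\leq n$, we can fix injections $\iota_z:[m]^{w_z}\to[n]$, sending the empty string to $1$ whenever $w_z=0$. Set
\[
\pi_p\Bigl(y^{(p)}_{\iota_{p-1}(u),\,\iota_p(u')}\Bigr)=x_{p,\alpha}
\]
whenever one of $u,u'$ is obtained from the other by appending $\alpha$. Let $\pi_p$ send all other variables to $0$. Then $\pi(\IMM_{n,d})=P_w$, so $\IMM_{n,d}$ passes $(w,m)$ at width $1$. Theorem~\ref{thm:refined} gives the lower bound $2^{\tau^2k/8}=d^{\Omega(\sqrt{\log n})}$.
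\end{proof}

\subsection{The elementary symmetric polynomials}
\label{sec:esym}

For a fixed colouring $w$, the polynomial $P_w$ has a small formula. We embed that formula in $E^d_N$ with the construction of Ben-Or and Cleve~\cite{BC}, as in the completeness theorem of Dutta, Gesmundo, Ikenmeyer, Jindal and Lysikov~\cite{DGIJL}. Below, $e_{ij}$ denotes a $3\times3$ matrix unit.

\begin{lemma}
\label{lem:embed}
Let $w=(w_0,\ldots,w_\ell)$ be a profile with values in $\{0,1,2\}$, where $\ell\geq1$, and let $m\geq2$. There are $3\times3$ matrices $A_1,\ldots,A_t$ of linear forms, with $t\leq(2\ell)^6(2m)^4$, such that $E^\ell_t(A_1,\ldots,A_t)=P_w\,e_{13}$.
\end{lemma}

\begin{proof}
The polynomial $P_w$ factors at the points of colour $0$. Strictly between two consecutive such points, the bottom symbol of the stack is constant, and we sum over its $m$ values. Each summand factors at the points of colour $1$. In each remaining piece the second symbol is constant, and we sum over it. What is left is a monomial. Pieces with no interior point need no sum.

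This is a $\prod\sum\prod\sum\prod$ formula with product fan-in at most $\ell$ and sum fan-in at most $m$. Replacing its gates by balanced binary trees gives depth $\Delta\leq3\lceil\log\ell\rceil+2\lceil\log m\rceil$.

For distinct $i,j,l\in[3]$ and elements $g,h$ of any ring,
\begin{align*}
I+(g+h)e_{ij}&=(I+ge_{ij})(I+he_{ij}),\\
I+gh\,e_{ij}&=(I+ge_{il})(I+he_{lj})(I-ge_{il})(I-he_{lj}).
\end{align*}
By induction on depth, treating both signs and all pairs $i\neq j$ together, we obtain
\[
I+P_we_{13}=(I+A_1)\cdots(I+A_t),\qquad t\leq4^\Delta\leq(2\ell)^6(2m)^4,
\]
where each $A_i$ is a signed variable times a matrix unit. Now take the homogeneous parts of degree $\ell$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:esym}]
The size is at least $d$, so we may assume that $d$ is large. Put
\[
\tau=\Bigl\lfloor\tfrac14\sqrt{\log d}\Bigr\rfloor,\qquad m=81\cdot2^{\tau^2},\qquad k=\Bigl\lfloor\frac{\log d}{12(6\tau+12)}\Bigr\rfloor.
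\]
Then $L=2^{(6\tau+12)k}\leq d^{1/12}$ and $m^4=O(d^{1/4})$.

Let $w$ be an $L$-colouring, and let $\ell=L+1$. Apply Lemma~\ref{lem:embed} to the profile $w'=(w_0,\ldots,w_\ell)$. It gives $t=O(d^{3/4})$ matrices, so $t\leq d$. Define a substitution of width $3$ as follows.
\begin{itemize}
\item For $p\leq\ell$ and $i\leq t$, let $\pi_p(y_i)$ be $A_i$ with all variables outside $X_p$ set to $0$.
\item For $\ell<p\leq d$, let $\pi_p(y_{d+p})=x_pI$. This variable exists because $N\geq2d$.
\item All other values of $\pi$ are $0$.
\end{itemize}
On the first $\ell$ positions, this keeps the monomials of $E^\ell_t(A_1,\ldots,A_t)$ that lie in $X_1\cdots X_\ell$. All monomials of $P_{w'}$ do. Hence
\[
\pi(E^d_N)=P_{w'}\,x_{\ell+1}\cdots x_d\,e_{13}=P_w\,e_{13}.
\]
So $E^d_N$ passes $(w,m)$ at width $3$. Theorem~\ref{thm:refined} gives the lower bound $2^{\tau^2k/8}=2^{\Omega(\log^{3/2}d)}$.
\end{proof}

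\section{Tightness}
\label{sec:tight}

We now prove Theorem~\ref{thm:tight}. Put $\sigma=\lceil\sqrt{\log n}\rceil$. For a test $(w,m)$ as in the theorem, define the \emph{height} of $z$ to be $\rho_z=w_z\log m$. Thus $|\rho_z|\leq\sigma^2$.

Consider a binary tree that recursively cuts $(0,d]$ into single positions. The \emph{cost} of a node that cuts $(a,b]$ at $z$ is
\[
\bigl\lceil\min\{|\rho_z-\rho_a|,\,|\rho_b-\rho_z|\}\bigr\rceil.
\]
A tree of low cost gives a small formula for one test. This is the principle behind the characterization of the method by tree bias in~\cite{LST22}.

\begin{lemma}
\label{lem:match}
For every such tree there is a formula computing a polynomial of relative rank $1$ in $U_{(0,d]}$, built along the tree as follows. At a leaf $p$ it has a variable of $X_p$. At a node of cost $\kappa$ it has a sum of at most $2^\kappa$ products, each multiplying a formula built along the left subtree by one built along the right subtree.
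\end{lemma}

\begin{proof}
The index $\alpha$ of $x_{p,\alpha}$ has $|w_p-w_{p-1}|$ coordinates. Call them positive if $p$ is rising and negative if $p$ is falling. We match coordinates of opposite signs, working up the tree. A node with interval $(a,b]$ will have $|w_b-w_a|$ unmatched coordinates, all with the sign of $w_b-w_a$. If the unmatched coordinates of its two children have opposite signs, we match $\lambda=\min\{|w_z-w_a|,|w_b-w_z|\}$ pairs of them. Otherwise we match $\lambda=0$ pairs.

For a node and an assignment to its unmatched coordinates, take the sum of all monomials on its interval that respect the assignment and agree on every pair matched in its subtree. At a leaf this is one variable. At an internal node, summing over the values of the newly matched pairs writes it as a sum of $m^\lambda\leq2^\kappa$ products of such polynomials for the children. At the root all coordinates are matched, so the coefficient matrix is a permutation matrix.
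\end{proof}

To serve all tests with one formula, we need trees that are shallow as well as cheap. The formula can then afford to try all of them.

\begin{lemma}
\label{lem:tree}
Let an interval be divided into $t\leq2^\sigma$ pieces. There is a binary tree cutting it into these pieces in which every root-to-leaf path has at most $6\sigma$ internal nodes and total cost at most $20\sigma^2$.
\end{lemma}

\begin{proof}
Number the division points $0,\ldots,t$ and measure lengths in pieces. The \emph{class} of a point of height $\rho$ is $\lfloor\rho/\sigma\rfloor\in\{-\sigma,\ldots,\sigma\}$. To cut $[a,b]$, consider its interior points of least class, and choose one that is closest to the midpoint. Along any path, the classes of the cuts do not decrease.

\emph{Depth.} We claim that an internal grandchild of a node has either at most half the node's length or a cut of larger class. Let the node cut $[a,b]$ at $z$, and let $\mu=(a+b)/2$. By symmetry assume $z\leq\mu$. The left child has at most half the length, so consider the right child $[z,b]$ and its cut $z'$. We may assume that $z'$ has the same class as $z$.

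By the choice of $z$, every interior point of $[z,b]$ of that class is at least $\mu$. In particular, $[z',b]$ has at most half the length. If the cut $c$ of $[z,z']$ also has that class, then $z'$ is at least as close as $c$ to $(z+b)/2$. Since $c<z'$, this gives $c+z'\leq z+b$. Hence $z'-z\leq b-c\leq b-\mu$, which proves the claim.

Along the internal nodes of a path, the length can halve at most $\sigma-1$ times and the class can increase at most $2\sigma$ times. So there are at most $6\sigma$ such nodes.

\emph{Cost.} Each step along a path replaces one endpoint by the cut. The cost of the node is at most one more than the absolute change in height of that endpoint. The first replacement on each side changes the height by at most $2\sigma^2$. A later replacement that raises the class by $j\geq0$ changes it by at most $\sigma(j+1)$, and these values of $j$ sum to at most $2\sigma$ on each side. The total cost is at most $4\sigma^2+4\sigma^2+6\sigma(\sigma+1)\leq20\sigma^2$.
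\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tight}]
We define a formula $\Phi_J$ for an interval $J$ by recursion. All leaves carry distinct variables. If $|J|=1$, then $\Phi_J$ is a variable. Otherwise, divide $J$ into $t=\min\{|J|,2^\sigma\}$ pieces $J_1,\ldots,J_t$ whose lengths differ by at most one. Let
\[
\Phi_J=\Psi(0,t,6\sigma,20\sigma^2),
\]
where the last two arguments are budgets for depth and cost. Here $\Psi(a,a+1,D,S)$ is a fresh copy of $\Phi_{J_{a+1}}$. For $b-a\geq2$ we set $\Psi(a,b,0,S)=0$ and, for $D\geq1$,
\[
\Psi(a,b,D,S)=\sum_{a<z<b}\ \sum_{\kappa=0}^{S}\ \sum_{i=1}^{2^\kappa}\Psi(a,z,D-1,S-\kappa)\cdot\Psi(z,b,D-1,S-\kappa).
\]
Every summand uses fresh copies, and products with a zero factor are omitted. The formula $\Phi_{(0,d]}$ is homogeneous of degree $d$.

By induction on $D$, for $S\leq20\sigma^2$ the formula $\Psi(a,b,D,S)$ contains at most
\[
\bigl(2^{\sigma+1}(20\sigma^2+1)\bigr)^D\,2^S
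\]
copies of the formulas $\Phi_{J_i}$. So $\Phi_J$ contains $2^{O(\sigma^2)}$ copies. The recursion on intervals ends after $\lceil\log d/\sigma\rceil$ stages. The size of $\Phi_{(0,d]}$ is therefore
\[
2^{O(\sigma^2+\sigma\log d)}=n^{O(1)}d^{O(\sqrt{\log n})}.
\]

Given a test, apply Lemma~\ref{lem:tree} to every interval in the recursion. Join the resulting trees into one tree on $(0,d]$, and apply Lemma~\ref{lem:match}. Within each stage, every path respects both budgets. The resulting formula is therefore obtained from $\Phi_{(0,d]}$ by setting the leaves of unused summands to $0$ and replacing each other leaf, at position $p$, by a variable of $X_p$. This is a substitution of width $1$.
\end{proof}

\section{Conclusion and Open questions}
\label{sec:final}

The homogeneous non-commutative formula size of $\IMM_{n,n}$ is $n^{(\log n)^{\Theta(1)}}$, with the power of $\log n$ between $1/2$ and $1$. We end with three questions that the proof does not settle.

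\paragraph*{The optimal exponent.} We expect that size $n^{\Omega(\log n)}$ is necessary. By Theorem~\ref{thm:tight}, a proof must use more about $\IMM$ than the fact that it passes the rank tests considered here.

\paragraph*{Inhomogeneous formulas.} The union bound in Lemma~\ref{lem:colour} relies on each product gate having a single cut. An inhomogeneous product gate makes many cuts at once. Section~\ref{sec:esym} shows that, over a large enough field, a polynomial-size depth-$3$ formula passes all the tests we use. Does the bound of Theorem~\ref{thm:main} hold without homogeneity?

\paragraph*{Commutative formulas.} A commutative formula can join the parts to the left and to the right of a window in a single factor, in which their changes of colour cancel. Our argument therefore gives nothing new for set-multilinear formulas, and it does not decide whether commutative formulas can be homogenized at polynomial cost. Do set-multilinear formulas for $\IMM_{n,n}$ need size $n^{(\log n)^{\Omega(1)}}$?

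\end{document}
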